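\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools,xcolor}
\usepackage[margin=1.5in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue!40!black,
citecolor=blue!40!black,urlcolor=blue!40!black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hone}{H_0^1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Universality of the second eigenfunction]{On the universality of the second Dirichlet eigenfunction in convex domains in $\R^n$}
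\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge3$.
We prove that every harmonic function on $\R^n$ is a locally uniform limit of second Dirichlet eigenfunctions of convex domains with analytic boundary, and that every finite jet of a solution of the Helmholtz equation is attained exactly by such an eigenfunction.
The approximation also holds at the boundary.
It follows that the second nodal set of a convex domain can have singular points of any order, arbitrarily complicated topology, and arbitrarily many boundary components.
This disproves Liboff's conjecture of 1994.
It also shows that Courant's theorem and Payne's property are the only restrictions on the signs of a second eigenfunction on given compact sets.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

For a bounded domain $\Omega\subset\R^n$, denote by $\lambda_1(\Omega)<\lambda_2(\Omega)\le\cdots$ the eigenvalues of the Dirichlet Laplacian.
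A \emph{second eigenfunction} of $\Omega$ is a nonzero real solution of
\begin{equation}\label{eq:eigenproblem}
\begin{cases}
-\Delta u=\lambda_2(\Omega)u&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
By Courant's theorem, the nodal domains $\{u>0\}$ and $\{u<0\}$ are connected.
We study their shape, and that of the nodal set $Z(u)=\{x\in\Omega:u(x)=0\}$, when $\Omega$ is convex.

In the plane the answer is classical.
Payne \cite{Payne} conjectured in 1967 that the nodal line is never closed.
Melas \cite{Melas} and Alessandrini \cite{Alessandrini} proved that in a convex planar domain it is a regular simple arc which meets the boundary at exactly two points.
Chen, Long and Zhang \cite{CLZplane} recently reached the same conclusion, in terms of prime ends, for all bounded simply connected planar domains.
For domains with holes the conjecture is false \cite{HHN,FreitasLeylekian}.

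Yau \cite[Problem~45]{Yau} asked how much of this picture survives in higher dimensions.
Liboff \cite{Liboff} conjectured in 1994 that the second nodal surface of a convex domain in $\R^3$ meets the boundary in a single simple closed curve; see also the survey \cite{GrebenkovNguyen}.
After partial results of Jerison \cite{Jerison} and Damascelli \cite{Damascelli}, Sun \cite{Sun} proved that every second eigenfunction of a bounded convex domain in $\R^n$ has \emph{Payne's property}
\begin{equation}\label{eq:payne}
\overline{Z(u)}\cap\partial\Omega\ne\varnothing.
\end{equation}
Chen, Long and Zhang \cite{CLZconvex} showed that the multiplicity of $\lambda_2$ on such a domain is at most $n$.
These results leave open whether $Z(u)$ is smooth, whether it is a disk, and whether the nodal domains are balls.

Complicated nodal sets have been constructed in other settings.
Fournais \cite{Fournais} and Kennedy \cite{Kennedy} found nonconvex domains with closed second nodal surfaces.
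Enciso and Peralta-Salas \cite{EPSnodal} prescribed nodal sets of low eigenfunctions by choosing the Riemannian metric, and with Steinerberger \cite{EPSS} they did so within a conformal class.
Local limits of eigenfunctions on Euclidean domains are studied in \cite{EGP}, as the index tends to infinity.
In our problem the metric is flat, the domain is convex, and the index is two.

We show that for $n\ge3$ these three constraints place no restriction on the local shape of the eigenfunction.
Let $\cK_n$ be the class of bounded convex domains in $\R^n$ whose boundary is real-analytic with positive principal curvatures, and whose second eigenvalue is simple.
We write $B_R=B_R(0)$ and $x=(x',x_n)$.

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $h\not\equiv0$ be harmonic in $\R^n$, and let $R,\eps>0$ and $l\in\mathbb N$.
\begin{enumerate}
\item[(i)] There are $\Omega\in\cK_n$ with $B_R\Subset\Omega$ and a second eigenfunction $u$ of $\Omega$ such that
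\[
\norm{u-h}_{C^l(B_R)}<\eps.
\]
\item[(ii)] If $h=0$ on $\{x_n=0\}$, there are also $\Omega\in\cK_n$, a second eigenfunction $u$ of $\Omega$, and a smooth function $g$ such that $\Omega\cap B_R=\{x\in B_R:x_n>g(x')\}$ and
\[
\norm g_{C^l(\{|x'|\le R\})}+\norm{u-h}_{C^l(\Omega\cap B_R)}<\eps.
\]
\end{enumerate}
\end{theorem}

If $B_R\subset\Omega$, then $\lambda_2(\Omega)\le\lambda_2(B_1)R^{-2}$.
Hence the locally uniform limits of second eigenfunctions of convex domains exhausting $\R^n$ are precisely the harmonic functions.
Singular points of a nodal set are unstable and cannot be produced by approximation alone.
For them we have an exact statement.

\begin{theorem}\label{thm:jets}
Let $n\ge3$, let $v\not\equiv0$ solve $\Delta v+v=0$ in a ball centered at the origin of $\R^n$, and let $k\in\mathbb N$.
There are $\Omega\in\cK_n$, with $0\in\Omega$ and $\lambda_2(\Omega)=1$, and a second eigenfunction $u$ of $\Omega$ such that
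\[
u(x)=v(x)+O(|x|^{k+1})\qquad\text{as }x\to0.
\]
In particular, $u$ can vanish to any order, with any nonzero homogeneous harmonic polynomial as its leading term.
\end{theorem}

The first consequence is a converse to Sun's theorem.
For a compact set $E\subset\R^n$, let $\widehat E$ be the union of $E$ and the bounded components of $\R^n\setminus E$.

\begin{corollary}\label{cor:signs}
Let $n\ge3$ and let $E_+,E_-\subset\R^n$ be compact.
The following are equivalent.
\begin{enumerate}
\item[(a)] Some bounded convex domain containing $E_+\cup E_-$ has a second eigenfunction which is positive on $E_+$ and negative on $E_-$.
\item[(b)] $\widehat E_+\cap E_-=\varnothing$ and $E_+\cap\widehat E_-=\varnothing$.
\end{enumerate}
The domain in \textup{(a)} can then be chosen in $\cK_n$.
\end{corollary}

The second consequence concerns the topology of the nodal set and of the nodal domains.

\begin{corollary}\label{cor:topology}
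Let $n\ge3$.
Each of the following is satisfied by a second eigenfunction $u$ of some $\Omega\in\cK_n$.
\begin{enumerate}
\item[(a)] Given a smooth closed hypersurface $\Sigma\subset\R^{n-1}$, not necessarily connected, a union of components of $\overline{Z(u)}\cap\partial\Omega$ is diffeomorphic to $\Sigma$.
\item[(b)] Given a smooth compact two-sided hypersurface $M\subset\R^n$, each component of which has nonempty boundary, we have $\Phi(M)\subset Z(u)\cap\{\nabla u\ne0\}$ for a diffeomorphism $\Phi$ of $\R^n$ as close to the identity in $C^1$ as we wish.
\item[(c)] Given a bounded smooth domain $Y\subset\R^n$ with connected boundary, the nodal domain $\{u>0\}$ retracts onto a subset diffeomorphic to $\overline Y$.
\end{enumerate}
\end{corollary}

Taking $n=3$ and a union of circles in (a) disproves Liboff's conjecture.
By (b), a second nodal surface in a convex domain in $\R^3$ can have arbitrarily large genus.
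By (c), the fundamental group of a nodal domain can contain any knot group when $n=3$, and any finitely presented group when $n\ge5$.

\begin{remark}
Theorem~\ref{thm:jets} is false for $n=2$, where $\nabla u\ne0$ on $Z(u)$.
For $n\ge3$ our results prescribe a part of the nodal set.
We do not determine which isotopy types occur as the whole of $Z(u)$.
\end{remark}

The construction uses two scales.
We start from a symmetric convex domain with a conical vertex, where one of the dihedral angles is $\pi/N$.
We arrange that the second eigenfunction is odd across the hyperplane bisecting this angle.
It then vanishes at the vertex to higher order than at least $N/2$ independent harmonic polynomials of the cone.
A small convex perturbation far from the vertex can introduce any small combination of these polynomials, and this combination dominates the eigenfunction close enough to the vertex.

The polynomials obtained in this way are special, and they do not have arbitrary jets.
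We therefore cut off the vertex at a much smaller scale.
This replaces each polynomial by a harmonic function on a truncated cone.
If the truncation is chosen to maximize the rank of the jet map at a given point, then that map is onto.
Rescaling about the point gives Theorem~\ref{thm:main}, and a fixed point argument gives Theorem~\ref{thm:jets}.

Several ingredients are borrowed.
Lemma~\ref{lem:runge} is a form of the Lax--Malgrange duality argument for Runge approximation.
Hadamard's formula is combined with unique continuation as in the theory of generic domains \cite{Uhlenbeck,Henry,PayneZhao}.
Passing from approximate to exact spectral data by a topological argument goes back to Colin de Verdi\`ere \cite{CdV}.
The harmonic function in the proof of Corollary~\ref{cor:topology}(b) is built as in \cite{EPSlevel}.

Section~\ref{sec:preliminaries} collects facts about smoothing, reflection and domain variation.
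Section~\ref{sec:perturbations} constructs the two domains described above.
We join them in Section~\ref{sec:proof} to prove the theorems, and deduce the corollaries in Section~\ref{sec:corollaries}.

\section{Preliminaries}\label{sec:preliminaries}

From now on $n\ge3$.
For an open set $G$, let $\cD(G)$ be the completion of $C_c^\infty(G)$ in the norm $\norm{\nabla\cdot}_{L^2}$, with its elements extended by zero.
It embeds in $L^{2n/(n-2)}(\R^n)$, and it equals $\Hone(G)$ when $G$ is bounded.
We put
\[
Q_\lambda(v,w)=\int_G\nabla v\cdot\nabla w-\lambda\int_Gvw,
\]
where $G$ is clear from the context and the last term is omitted if $\lambda=0$.

Bounded convex domains are given the Hausdorff topology of their closures.
Every $\lambda_i$ is continuous in this topology.
Where $\lambda_2$ is simple, the orthogonal projection $\mathsf E_\Omega$ of $L^2(\R^n)$ onto the second eigenspace of $\Omega$ is continuous in operator norm; see \cite{Daners,HenrotPierre}.

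\begin{lemma}\label{lem:smoothing}
Let $\mathcal F$ be a compact family of bounded convex domains which have a common point and simple second eigenvalues.
There are $\eta_0>0$ and convex domains $\Omega^\eta\subset\Omega$, depending continuously on $(\Omega,\eta)\in\mathcal F\times[0,\eta_0]$, such that $\Omega^0=\Omega$ and $\Omega^\eta\in\cK_n$ for $\eta>0$.
Near any point of the relative interior of a flat face of $\Omega$, the boundaries $\partial\Omega^\eta$ converge smoothly to $\partial\Omega$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Take the common point as origin, and let $p$ be the gauge function of $\Omega$.
These functions depend continuously on $\Omega$, are uniformly Lipschitz, and are uniformly comparable to $|x|$.
Define
\[
p_\eta(x)=\pi^{-n/2}\int_{\R^n}p(x-\eta y)e^{-|y|^2}\,dy,
\qquad\Omega^\eta=\{p_\eta<1\}.
\]
Then $p_\eta$ is convex and $p\le p_\eta\le p+C\eta$.
Once $C\eta_0<1/2$, the domains $\Omega^\eta$ depend continuously on $(\Omega,\eta)$, and $\nabla p_\eta\ne0$ on $\partial\Omega^\eta$ for $\eta>0$.
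The function $p_\eta$ is real-analytic for $\eta>0$.
Its Hessian is positive definite, because $\partial_e^2p$ is a nonzero nonnegative measure for each unit vector $e$.
Simplicity of $\lambda_2$ for small $\eta_0$ follows from compactness.
Finally, $p$ is affine near a relative interior point of a flat face, so $p_\eta\to p$ smoothly there.
\end{proof}

Write $\zeta=x_1+ix_2$ and $z=(x_3,\ldots,x_n)$.
For an integer $N\ge2$, set
\begin{equation}\label{eq:cone}
\cC=\Bigl\{|\arg\zeta|<\frac{\pi}{2N},\ x_3>0,\ldots,x_n>0\Bigr\},
\qquad m=2N+n-2.
\end{equation}
By a \emph{chamber} $T$ we mean one of the sets $\R^n$, $\{x_n>0\}$ and $\cC$.
The reflections in the faces of $T$ generate a finite group $W$ with fundamental domain $T$; the group is trivial if $T=\R^n$.
A function $f$ is \emph{alternating} if $f\circ\gamma=\det(\gamma)f$ for all $\gamma\in W$.
Let $\cP_k(T)$ be the space of alternating harmonic polynomials of degree at most $k$, and abbreviate $\cP=\cP_{m-1}(\cC)$.
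We have
\begin{equation}\label{eq:dimension}
\dim\cP\ge N/2.
\end{equation}
Indeed, let $V_j$ be the span of the $j+1$ alternating polynomials
\[
\operatorname{Re}(\zeta^N)\,x_3\cdots x_n\,|\zeta|^{2i}x_n^{2(j-i)},\qquad0\le i\le j,
\]
and let $V_{-1}=\{0\}$.
The Laplacian maps $V_j$ into $V_{j-1}$, so $V_j$ contains a nonzero harmonic polynomial.
Its degree $N+n-2+2j$ is less than $m$ when $2j<N$.

Suppose that a domain $G$ coincides with $a+T$ in $B_r(a)$.
Let $w\in H^1(G\cap B_r(a))$ solve $(\Delta+\lambda)w=0$ and vanish on $\partial G\cap B_r(a)$.
The alternating extension of $w(a+\cdot)$ solves the same equation in $B_r$.
To see this, note that testing the extension against $\varphi$ amounts to testing $w(a+\cdot)$ against $\sum_\gamma\det(\gamma)\varphi\circ\gamma$, which vanishes on $\partial T$.
The extension is therefore analytic, and we use it whenever we expand $w$ near $a$.

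Every polynomial is, in a unique way, the sum of a harmonic polynomial and a multiple of $|x|^2$.
Let
\[
\Pi_{a,k}w\in\cP_k(T)
\]
be the harmonic part of the Taylor polynomial of degree $k$ of $w(a+\cdot)$.
If $h_0,\ldots,h_k$ are the homogeneous components of $\Pi_{a,k}w$, then
\begin{equation}\label{eq:expansion}
w(a+x)=\sum_{d=0}^k\kappa_d(\lambda|x|^2)h_d(x)+O(|x|^{k+1}),
\end{equation}
where
\[
\kappa_d(t)=\sum_{j\ge0}\frac{\Gamma(d+n/2)}{j!\,\Gamma(j+d+n/2)}\Bigl(-\frac t4\Bigr)^j.
\]
Indeed, each term of the sum in \eqref{eq:expansion} solves the equation, so the remainder is a solution annihilated by $\Pi_{0,k}$.
The leading Taylor term of a nonzero solution is harmonic, so here it has degree greater than $k$.
By interior estimates, the error is uniform in $B_{r/2}$ when $\lambda$ and the $L^2$ norm of $w$ stay bounded.

A \emph{curved patch} of a convex domain $G$ is an open ball $U$ such that $\partial G\cap U$ is a nonempty smooth hypersurface with positive principal curvatures.
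For $X\in C_c^\infty(U;\R^n)$ and small $t$, the domain $G_t=(\id+tX)(G)$ is connected and locally convex, hence convex.
It equals $G$ outside $U$, and $U$ is a curved patch of $G_t$.

Let $\nu$ be the outer normal.
We will use unique continuation in the following form: a solution of $(\Delta+\lambda)w=0$ in $G$, or in $G$ minus a point, with $w=\partial_\nu w=0$ on $\partial G\cap U$ is identically zero.
This holds because its extension by zero across $\partial G\cap U$ is an analytic solution.

Finally, suppose that $G$ is bounded, that $\lambda=\lambda_2(G)$ is simple, and that $u$ is a normalized second eigenfunction.
Then $\lambda_2(G_t)$ and the pullback to $\Hone(G)$ of a normalized eigenfunction $u_t$ depend smoothly on $t$.
The same holds for finitely many vector fields and parameters.
The derivatives $\lambda'$ and $u'$ at $t=0$ satisfy Hadamard's formulas \cite[Section~5.7]{HenrotPierre}
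\begin{equation}\label{eq:hadamard}
\begin{gathered}
\lambda'=-\int_{\partial G}(X\cdot\nu)(\partial_\nu u)^2,\\
(\Delta+\lambda)u'=-\lambda'u\ \text{ in }G,
\qquad u'=-(X\cdot\nu)\partial_\nu u\ \text{ on }\partial G.
\end{gathered}
\end{equation}
Only the smoothness of $\partial G$ in $U$ is needed here, since $X$ vanishes elsewhere.

\section{Convex perturbations}\label{sec:perturbations}

We begin by showing that boundary data on a curved patch control any finite number of Taylor coefficients at a point away from the patch.

\begin{lemma}\label{lem:runge}
Let $G$ be a convex domain which coincides with $a+T$ in $B_r(a)$, where $T$ is a chamber, and let $U$ be a curved patch disjoint from $B_r(a)$.
Let $\lambda\ge0$, with $\lambda=0$ if $G$ is unbounded, and set
\[
\cS=\{w\in\cD(G)+C_c^\infty(U):(\Delta+\lambda)w=0\text{ in }G\}.
\]
Then $\Pi_{a,k}:\cS\to\cP_k(T)$ is onto for every $k$.
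\end{lemma}

\begin{proof}
We may take $a=0$.
The pairing $(q_1,q_2)\mapsto q_1(\partial)q_2(0)$ is an inner product on polynomials, for which harmonic polynomials are orthogonal to multiples of $|x|^2$.
Thus, if $q\in\cP_k(T)$ is orthogonal to the range, then
\begin{equation}\label{eq:annihilator}
q(\partial)w(0)=0\qquad\text{for all }w\in\cS.
\end{equation}
We must show that $q=0$.

Let $F$ be a real radial solution of $(\Delta+\lambda)F=\delta_0$, and put $S=q(-\partial)F$.
This distribution is alternating and smooth away from the origin.
Choose a radial $\xi\in C_c^\infty(B_r)$ equal to one near the origin.
Then
\[
(\Delta+\lambda)(\xi S)=q(-\partial)\delta_0+f,
\]
where $f\in C_c^\infty(B_r\setminus\{0\})$ is alternating.
Pairing this identity with the alternating extension of $w\in\cS$ gives $0=q(\partial)w(0)+|W|\int_Gfw$.
By \eqref{eq:annihilator}, we have $\int_Gfw=0$ for all $w\in\cS$.

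The space $\mathcal N=\cS\cap\cD(G)$ is finite-dimensional, and it is zero if $\lambda=0$.
Since $f$ is orthogonal to $\mathcal N$, there is $\psi\in\cD(G)$ with $(\Delta+\lambda)\psi=f$ in $G$.
This follows from the Fredholm alternative, or from the Riesz theorem if $\lambda=0$.
For the same reason, if $\varphi\in C_c^\infty(U)$ satisfies
\begin{equation}\label{eq:solvability}
Q_\lambda(\varphi,e)=\int_{\partial G}\varphi\,\partial_\nu e=0\qquad\text{for all }e\in\mathcal N,
\end{equation}
then there is $w\in\cS$ with $w-\varphi\in\cD(G)$.
As $f=0$ in $U$, we obtain
\[
0=Q_\lambda(w,\psi)=Q_\lambda(w-\varphi,\psi)+Q_\lambda(\varphi,\psi)
=-\int_Gfw+\int_{\partial G}\varphi\,\partial_\nu\psi.
\]
Hence $\int_{\partial G}\varphi\,\partial_\nu\psi=0$ whenever \eqref{eq:solvability} holds.
By linear algebra, $\partial_\nu\psi=\partial_\nu e$ on $\partial G\cap U$ for some $e\in\mathcal N$.

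The function $\psi-e-\xi S$ solves the homogeneous equation in $G\setminus\{0\}$ and has zero Cauchy data on $\partial G\cap U$.
It therefore vanishes.
Near the origin, the alternating extension $\widetilde S$ of $\psi-e$ is an analytic solution, and $S=\widetilde S$ away from the origin.
Thus $S-\widetilde S=q_1(-\partial)\delta_0$ for a polynomial $q_1$.
Applying $\Delta+\lambda$ yields $q=(|x|^2+\lambda)q_1$.
The top homogeneous component of $q$ is then both harmonic and divisible by $|x|^2$, which forces $q=0$.
\end{proof}

Next we construct a convex domain whose second eigenfunction changes sign across the narrow direction of the cone \eqref{eq:cone}.

\begin{lemma}\label{lem:base}
For every $N\ge2$ there is a bounded convex domain $G$ which coincides with $\cC$ near the origin, has a curved patch, and has a simple second eigenvalue whose eigenfunction $u$ is odd in $x_2$.
Moreover, $\Pi_{0,m-1}u=0$.
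\end{lemma}

\begin{proof}
In the space $\R^{n-1}$ of the variables $(x_1,z)$, let $\rho$ be the distance to $(-1,0)$.
For $0<\alpha<1$, consider the convex sector
\[
D=\{x_3>0,\ldots,x_n>0,\ |z|<\alpha(x_1+1),\ \rho<5\}
\]
and its subset $D'=D\cap\{\rho>3\}$, on which $x_1>1$.
We claim that, as $\alpha\to0$,
\begin{equation}\label{eq:sector}
\lambda_2(D)-\lambda_1(D)\longrightarrow\infty,
\qquad\lambda_1(D')-\lambda_1(D)\longrightarrow0.
\end{equation}

Let $\Lambda_i$ be the Dirichlet eigenvalues of the cross-section of $D$ in $\mathbb S^{n-2}$.
The numbers $\alpha^2\Lambda_i$ converge to the Dirichlet eigenvalues of $\{|z|<1,\ x_3>0,\ldots,x_n>0\}\subset\R^{n-2}$.
Hence $\Lambda_1\to\infty$ and $\Lambda_2-\Lambda_1\to\infty$.
Put $\sigma_i=(\Lambda_i+(n-3)^2/4)^{1/2}$.
By separation of variables, the eigenvalues of $D$ are those of the operators
\[
-\frac{d^2}{d\rho^2}+\frac{\sigma_i^2-1/4}{\rho^2}\qquad\text{on }(0,5).
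\]
They equal $j_{\sigma_i,s}^2/25$, where $j_{\sigma,s}$ is the $s$th positive zero of the Bessel function $J_\sigma$.
Comparing the potentials gives $j_{\sigma_2,1}^2-j_{\sigma_1,1}^2\ge\Lambda_2-\Lambda_1$.
For fixed $s$ we have
\[
j_{\sigma,s}=\sigma+c_s\sigma^{1/3}+O(\sigma^{-1/3})\qquad\text{as }\sigma\to\infty,
\]
with $0<c_1<c_2$ \cite[Section~10.21]{NIST}.
Thus $j_{\sigma_1,2}^2-j_{\sigma_1,1}^2\to\infty$ as well, which proves the first limit in \eqref{eq:sector}.

If $\phi$ is the normalized ground state of $D$, then
\[
\Lambda_1\int_D\frac{\phi^2}{\rho^2}\le\lambda_1(D)=(1+o(1))\frac{\Lambda_1}{25}.
\]
Since $\rho<5$ on $D$, it follows that $\int_{\{\rho<4\}}\phi^2\to0$.
Let $\xi=\min\{1,(\rho-3)^+\}$.
Then $\xi\phi\in\Hone(D')$, its $L^2$ norm tends to one, and
\[
Q_{\lambda_1(D)}(\xi\phi,\xi\phi)=\int_D|\nabla\xi|^2\phi^2\longrightarrow0.
\]
This proves the second limit.

Now put $\theta=\tan(\pi/2N)$, $I=\{|x_2|<\theta\}$ and $b=\pi^2/(4\theta^2)$.
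The eigenvalues of $I$ are $b,4b,9b,\ldots$.
By \eqref{eq:sector}, we can fix $\alpha$ so small that
\[
\lambda_1(D')+4b<\lambda_1(D)+9b=\lambda_3(D\times I).
\]
The convex domain $G'=(D\times I)\cap\cC$ is symmetric in $x_2$, coincides with $\cC$ near the origin, and contains $D'\times I$.
By domain monotonicity, its lowest eigenvalue on functions odd in $x_2$ is at most $\lambda_1(D')+4b$, which is less than $\lambda_3(G')$.
This eigenvalue is not $\lambda_1(G')$.
It is therefore $\lambda_2(G')$, and it is simple.

Let $G=G'\cap B_R$, with $R$ slightly smaller than $\sup_{G'}|x|$.
The sphere $\partial B_R$ provides a curved patch.
By continuity, $\lambda_2(G)$ is simple.
Its eigenfunction $u$ is even or odd in $x_2$, and it is close in $L^2$ to that of $G'$, so it is odd.

The alternating extension of $u$ is analytic near the origin.
It vanishes on the faces of $\cC$, on $\{x_2=0\}$, and on their images under $W$.
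Hence each of its homogeneous Taylor terms vanishes on the $m$ distinct hyperplanes which make up the set $\{\operatorname{Im}(\zeta^{2N})x_3\cdots x_n=0\}$.
All terms of degree less than $m$ are therefore zero.
\end{proof}

Breaking the symmetry restores the missing terms, with arbitrary small coefficients.

\begin{proposition}\label{prop:outer}
Let $G$ be as in Lemma~\ref{lem:base}.
There is $r_0>0$ such that, for all $P$ in a neighborhood of $0$ in $\cP$, one can find a bounded convex domain $G_P$ and an $L^2$-normalized second eigenfunction $u_P$ of $G_P$ with
\[
G_P\cap B_{r_0}=\cC\cap B_{r_0},\qquad\Pi_{0,m-1}u_P=P.
\]
The domain $G_P$ and the function $u_P\in L^2(\R^n)$ depend continuously on $P$, and $G_0=G$.
\end{proposition}

\begin{proof}
Let $u$ be a normalized second eigenfunction of $G$, and let $\lambda=\lambda_2(G)$.
By unique continuation, we can shrink the curved patch $U$ so that $\partial_\nu u\ne0$ on $\partial G\cap U$.
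We may also assume that $G=\cC$ in a ball $B_{r_0}$ disjoint from $U$.

Let $w\in\cS$, with $\cS$ as in Lemma~\ref{lem:runge}.
Choose $X\in C_c^\infty(U;\R^n)$ such that $-(X\cdot\nu)\partial_\nu u=w$ on $\partial G\cap U$.
By \eqref{eq:hadamard} and Green's formula,
\[
\lambda'=\int_{\partial G}w\,\partial_\nu u=Q_\lambda(w,u)=0.
\]
Thus $u'-w\in\Hone(G)$ solves the homogeneous equation and is a multiple of $u$.
Since $\Pi_{0,m-1}u=0$, we get $\Pi_{0,m-1}u'=\Pi_{0,m-1}w$.

By Lemma~\ref{lem:runge}, we can therefore choose $X_1,\ldots,X_J$ for which the polynomials $\Pi_{0,m-1}u'$ form a basis of $\cP$.
For small $s\in\R^J$, let $u_s$ be the corresponding normalized eigenfunction of the convex domain $(\id+\sum_is_iX_i)(G)$.
The perturbation is the identity in $B_{r_0}$.
By reflection and interior estimates, the map $s\mapsto\Pi_{0,m-1}u_s$ is smooth.
It vanishes at $s=0$ and has invertible derivative there.
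The inverse function theorem gives the required family.
\end{proof}

We turn to the small scale.
A \emph{truncated cone} is a convex domain $K\subset\cC$ which coincides with $\cC$ outside $B_1$ and has a curved patch $U\Subset\cC\cap B_1$.
Such domains exist.
Indeed, the unit vector $e$ in the direction $(1,0,1,\ldots,1)$ lies in $\cC$ and satisfies $x\cdot e\ge c|x|$ on $\cC$, with $c>0$.
For small $\tau>0$ we may take
\[
K=\cC\cap\Bigl\{x\cdot e>\tau\sqrt{1+|x-(x\cdot e)e|^2}\Bigr\},
\]
with a curved patch centered at $\tau e$.

Fix $\chi\in C_c^\infty(B_2)$ equal to one near $\overline{B_1}$.
For $P\in\cP$, the function $\Delta((1-\chi)P)$ is smooth and compactly supported.
By the Riesz theorem, there is a unique function $H_P=H_P^K$ such that
\begin{equation}\label{eq:HP}
\Delta H_P=0\ \text{ in }K,\qquad H_P-(1-\chi)P\in\cD(K).
\end{equation}
It vanishes on $\partial K$ and depends linearly on $P$.
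If $P\ne0$, then $H_P\not\equiv0$, because $(1-\chi)P\notin L^{2n/(n-2)}(K)$.

\begin{proposition}\label{prop:inner}
Let $k\in\mathbb N$ and $N\ge2\dim\cP_k(\R^n)$.
Let $a$ be a point with $|a|=3$ which lies either in $\cC$ or in the relative interior of the face $\{x_n=0\}$ of $\cC$.
Put $T=\R^n$ in the first case and $T=\{x_n>0\}$ in the second.
Then there is a truncated cone $K$ for which the linear map
\[
L_K:\cP\longrightarrow\cP_k(T),\qquad L_KP=\Pi_{a,k}H_P^K,
\]
is onto.
\end{proposition}

\begin{proof}
Choose a truncated cone $K$ for which the rank $d$ of $L_K$ is largest, and suppose that $d<\dim\cP_k(T)$.
By \eqref{eq:dimension}, there is $P\ne0$ with $L_KP=0$.
Since $H_P\not\equiv0$, we can shrink the curved patch $U$ so that $\partial_\nu H_P\ne0$ on $\partial K\cap U$.
Lemma~\ref{lem:runge}, with $\lambda=0$, gives a harmonic function $w\in\cD(K)+C_c^\infty(U)$ such that
\begin{equation}\label{eq:new-direction}
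\Pi_{a,k}w\notin L_K(\cP).
\end{equation}
Choose $X\in C_c^\infty(U;\R^n)$ with $-(X\cdot\nu)\partial_\nu H_P=w$ on $\partial K\cap U$, and put $\Phi_t=\id+tX$.
For small $t$, the domain $K_t=\Phi_t(K)$ is a truncated cone.

Pull the problem \eqref{eq:HP} on $K_t$ back to $K$.
Since $1-\chi=0$ in $U$, we obtain a coercive problem in $\cD(K)$ with a fixed right-hand side and with coefficients depending smoothly on $t$.
Consequently $L_{K_t}$ is smooth in $t$, and $H_P^{K_t}\circ\Phi_t$ has a derivative $\dot H\in\cD(K)$ at $t=0$.
The function $H'=\dot H-X\cdot\nabla H_P$ is the derivative of $H_P^{K_t}$ on compact subsets of $K$, so it is harmonic.
By the choice of $X$, we have $H'-w\in\cD(K)$.
Hence $H'=w$, and
\[
t^{-1}L_{K_t}P\longrightarrow\Pi_{a,k}w\qquad\text{as }t\to0.
\]
Choose $P_1,\ldots,P_d$ whose images form a basis of $L_K(\cP)$.
By \eqref{eq:new-direction}, the $d+1$ vectors $L_{K_t}P_1,\ldots,L_{K_t}P_d,t^{-1}L_{K_t}P$ have linearly independent limits.
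Thus $L_{K_t}$ has rank greater than $d$ for small $t\ne0$, contrary to the choice of $K$.
\end{proof}

\section{\texorpdfstring{Proofs of Theorems~\ref{thm:main} and~\ref{thm:jets}}{Proofs of the main theorems}}\label{sec:proof}

We insert a small copy of a truncated cone at the vertex of the domains from Proposition~\ref{prop:outer}.
After rescaling, the second eigenfunction converges to $H_P$.

\begin{lemma}\label{lem:gluing}
Let $K$ be a truncated cone and let $\mathcal B\subset\cP$ be compact.
For all small $\delta>0$ and all $P\in\mathcal B$, there are a bounded convex domain $\Omega_{P,\delta}$ with simple second eigenvalue and an element $u_{P,\delta}$ of its second eigenspace with the following properties.
\begin{enumerate}
\item[(a)] $\Omega_{P,\delta}$ coincides with $K$ in $B_{r_0/\delta}$.
\item[(b)] For fixed $\delta$, both $\Omega_{P,\delta}$ and $u_{P,\delta}\in L^2(\R^n)$ depend continuously on $P$.
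\item[(c)] As $\delta\to0$, we have $\lambda_2(\Omega_{P,\delta})\to0$ and $u_{P,\delta}\to H_P$ in $L^2(K\cap B_R)$ for every $R$, uniformly in $P\in\mathcal B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=m-\frac12$ and $P^\delta(x)=\delta^\beta P(x/\delta)$.
Since $\deg P\le m-1$, we have $P^\delta\to0$ uniformly on $\mathcal B$.
Using Proposition~\ref{prop:outer}, define
\[
\widetilde G=\delta^{-1}G_{P^\delta},\qquad
v(x)=\delta^{-\beta}u_{P^\delta}(\delta x),\qquad
\mu=\lambda_2(\widetilde G)=O(\delta^2).
\]
Let $P_d$ be the homogeneous components of $P$.
The expansion \eqref{eq:expansion} gives
\[
v(x)=\sum_{d<m}\kappa_d(\mu|x|^2)P_d(x)+O(\delta^{1/2}|x|^m)
\qquad\text{for }|x|<\frac{r_0}{2\delta}.
\]
Together with interior estimates for the alternating extension, this shows that
\begin{equation}\label{eq:v-limit}
v\longrightarrow P\quad\text{in }C^1(\cC\cap B_R)\text{ for every }R,
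\end{equation}
uniformly on $\mathcal B$.

The domain $\widetilde G$ is convex and agrees with $\cC$ near the origin, so $\widetilde G\subset\cC$.
Set
\[
\Omega=\Omega_{P,\delta}=\widetilde G\cap K.
\]
This convex domain satisfies (a) and equals $\widetilde G$ outside $B_1$.
In particular, $(1-\chi)v\in\Hone(\Omega)$.
Both $\delta\Omega$ and $\delta\widetilde G$ converge to $G$, uniformly on $\mathcal B$.
Hence, for small $\delta$, the eigenvalue $\lambda_2(\Omega)=O(\delta^2)$ is simple, and
\begin{equation}\label{eq:gap}
\mu\ge(1+c)\lambda_1(\Omega),\qquad\mu\le(1-c)\lambda_i(\Omega)\quad(i\ge3),
\end{equation}
with $c>0$ independent of $P$ and $\delta$.
Define
\[
u=u_{P,\delta}=\mathsf E_\Omega\bigl((1-\chi)v\bigr),\qquad w=u-(1-\chi)v.
\]
Property (b) follows from Proposition~\ref{prop:outer} and the continuity of $\mathsf E_\Omega$.

We claim that $w$ is bounded in $\cD(K)$.
It belongs to $\Hone(\Omega)$ and is orthogonal to the second eigenspace.
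Let $w^*$ be obtained from $w$ by reversing the sign of its component along the first eigenfunction of $\Omega$.
Then $\norm{\nabla w^*}_2=\norm{\nabla w}_2$, and \eqref{eq:gap} gives
\[
Q_\mu(w,w^*)\ge c\norm{\nabla w}_2^2.
\]
Now $Q_\mu(u,w^*)=0$ by orthogonality, and $Q_\mu(v,w^*)=0$ because $w^*\in\Hone(\widetilde G)$.
By \eqref{eq:v-limit} and the Sobolev inequality,
\[
Q_\mu(w,w^*)=Q_\mu(\chi v,w^*)\le C\norm{\nabla w}_2.
\]
The claim follows.

Take any $\delta_j\to0$ and $P_j\to P$ in $\mathcal B$.
Along a subsequence, the corresponding functions $w$ converge weakly in $\cD(K)$, and in $L^2$ on bounded sets, to some $w_\infty\in\cD(K)$.
By \eqref{eq:v-limit}, the functions $u_{P_j,\delta_j}$ converge to $(1-\chi)P+w_\infty$ in $L^2$ on bounded subsets of $K$.
The limit is harmonic in $K$, by (a) and because the eigenvalues tend to zero.
Uniqueness in \eqref{eq:HP} identifies it with $H_P$.
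Since $\mathcal B$ is compact, this proves (c).
\end{proof}

For $a$ as in Proposition~\ref{prop:inner}, reflection and interior estimates improve (c) to convergence of all derivatives in a fixed ball about $a$, uniformly in $P\in\mathcal B$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $T=\R^n$ in case (i) and $T=\{x_n>0\}$ in case (ii).
In the second case $h$ is odd in $x_n$, by the reflection principle.
The Taylor polynomials of $h$ converge to $h$ with all derivatives on compact sets, so we may assume that $h\in\cP_k(T)$ for some $k$.
We may also assume that $\eps<\sup_{T\cap B_{R/2}}|h|$, so that the function $u$ found below is nonzero.

Choose $N$, $a$ and $K$ as in Proposition~\ref{prop:inner}, and let $A:\cP_k(T)\to\cP$ be a linear right inverse of $L_K$.
The polynomials $h_t(x)=t^kh(x/t)$, $0<t\le1$, form a bounded subset of $\cP_k(T)$.
Therefore
\[
H_{Ah_t}(a+x)=h_t(x)+O(|x|^{k+1})
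\]
near $x=0$, uniformly in $t$.
It follows that the harmonic functions $t^{-k}H_{Ah_t}(a+tx)$ converge to $h$ locally uniformly as $t\to0$, and hence with all derivatives.

Fix $t$ small, put $P=Ah_t$, and then fix $\delta$ small.
By Lemma~\ref{lem:gluing}, the convex domain $\Omega_*=t^{-1}(\Omega_{P,\delta}-a)$ coincides with $T$ in $B_{4R}$ and has a simple second eigenvalue.
The function $u_*(x)=t^{-k}u_{P,\delta}(a+tx)$ lies in its second eigenspace and satisfies
\[
\norm{u_*-h}_{C^l(T\cap B_R)}<\eps/2.
\]

It remains to smooth the boundary.
Let $\Omega=\Omega_*^\eta$ be given by Lemma~\ref{lem:smoothing}, and put $u=\mathsf E_\Omega u_*$.
Then $u\to u_*$ in $L^2$ as $\eta\to0$.
In case (i), interior estimates give convergence in $C^l(B_R)$.
In case (ii), the sets $\partial\Omega\cap B_{2R}$ lie on graphs of functions $g$ which tend to zero with all derivatives.
Boundary estimates bound $u$ in $C^{l+1}(\Omega\cap B_{3R/2})$ uniformly in $\eta$, and interpolation gives $\norm{u-u_*}_{C^l(\Omega\cap B_R)}\to0$.
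In both cases any sufficiently small $\eta>0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jets}]
After increasing $k$, we may assume that the Taylor polynomial of degree $k$ of $v$ is nonzero.
Take $T=\R^n$, and choose $N$, $a$, $K$ and $A$ as in the preceding proof.
Let $\mathcal Q$ be the closed unit ball of a Euclidean norm $|\cdot|$ on $\cP_k(\R^n)$.

Apply Lemma~\ref{lem:gluing} with $\mathcal B=A(\mathcal Q)$.
For fixed small $\delta$, the domains $\Omega_{Aq,\delta}$, $q\in\mathcal Q$, form a compact family and contain $a$.
Using Lemma~\ref{lem:smoothing}, define
\[
\Omega_q=(\Omega_{Aq,\delta})^\eta\in\cK_n,\qquad
u_q=\mathsf E_{\Omega_q}u_{Aq,\delta},\qquad
\mu_q=\lambda_2(\Omega_q).
\]
We have $\Pi_{a,k}H_{Aq}=q$.
Choosing first $\delta$ and then $\eta$ small, we obtain a continuous map $\Psi(q)=\Pi_{a,k}u_q$ with
\[
|\Psi(q)-q|\le\tfrac12\qquad\text{for all }q\in\mathcal Q.
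\]
The map $V(q)=\Pi_{0,k}\bigl[v(\sqrt{\mu_q}\,\cdot\,)\bigr]$ is also continuous on $\mathcal Q$, so there is $\tau>0$ with $|\tau V|\le\frac12$.
By Brouwer's theorem, the map
\[
q\longmapsto q-\Psi(q)+\tau V(q)
\]
of $\mathcal Q$ into itself has a fixed point $q$.
At this point $\Psi(q)=\tau V(q)$.
The functions $u_q(a+x)$ and $\tau v(\sqrt{\mu_q}\,x)$ solve the same equation, so \eqref{eq:expansion} shows that they differ by $O(|x|^{k+1})$.
Hence
\[
\Omega=\sqrt{\mu_q}\,(\Omega_q-a),\qquad u(x)=\tau^{-1}u_q\bigl(a+x/\sqrt{\mu_q}\bigr)
\]
have the stated properties.
For the last assertion, take $v=\kappa_d(|x|^2)h_d(x)$ and $k=d$, where $h_d$ is the given homogeneous harmonic polynomial of degree $d$.
\end{proof}

\begin{remark}
The variable $x_n$ is needed twice.
It produces the large space in \eqref{eq:dimension}, and it allows the sector $D$ in Lemma~\ref{lem:base} to have a large spectral gap while its length stays fixed.
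\end{remark}

\section{Proofs of the corollaries}\label{sec:corollaries}

We use Walsh's theorem \cite[Chapter~1]{Gardiner}: if $E\subset\R^n$ is compact with connected complement, then every function harmonic near $E$ is a uniform limit on $E$ of harmonic polynomials.
The convergence can be taken with all derivatives in a neighborhood of $E$.
Indeed, if $E_s$ is the closed $s$-neighborhood of $E$, then the compact sets $\widehat{E_s}$ decrease to $E$ as $s\to0$, and the theorem applies to one of them.

\begin{proof}[Proof of Corollary~\ref{cor:signs}]
Assume (a), with domain $\Omega$ and eigenfunction $u$.
Then $E_+\cap E_-=\varnothing$.
Suppose that $E_-$ meets a bounded component $V$ of $\R^n\setminus E_+$.
The set $\overline V$ lies in the convex hull of $E_+$, so $V\Subset\Omega$.
The connected set $\{u<0\}$ meets $V$ and misses $\partial V\subset E_+$, hence it is contained in $V$.
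By the strong maximum principle, $u$ takes negative values near each of its zeros.
Thus $Z(u)\subset\overline V$, contradicting Sun's theorem \eqref{eq:payne}.
Exchanging the signs completes the proof of (b).

Assume (b).
Since $\partial\widehat E_\pm\subset E_\pm$, the compact set $\widehat E_+\cap\widehat E_-$ has empty boundary and is therefore empty.
The complements of $\widehat E_+$ and $\widehat E_-$ are connected open sets which cover $\R^n$.
Their intersection is connected by the Mayer--Vietoris sequence.
Walsh's theorem gives a harmonic polynomial which is within $1/2$ of $\pm1$ on $\widehat E_\pm$, and Theorem~\ref{thm:main}(i) yields (a) with a domain in $\cK_n$.
\end{proof}

We also need the stability of regular zeros.
Let $f$ be smooth near a compact set $E$, with $f=0$ and $\nabla f\ne0$ on $E$.
If a smooth function $\tilde f$ is close enough to $f$ in $C^2$ on a neighborhood of $E$, then
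\begin{equation}\label{eq:stability}
\tilde f\circ\Phi=f\quad\text{near }E
\end{equation}
for a diffeomorphism $\Phi$ of the ambient space which is close to the identity in $C^1$.
To construct $\Phi$, solve $\tilde f(x+t(x)\nabla f(x))=f(x)$ by the implicit function theorem and multiply $t$ by a cutoff.

\begin{proof}[Proof of Corollary~\ref{cor:topology}]
(a) Let $f$ be a signed distance to $\Sigma$, and let $q(x')$ be a polynomial close to $f$ in $C^2$ near $\Sigma$.
The polynomial
\[
h(x)=\sum_{j\ge0}\frac{(-1)^jx_n^{2j+1}}{(2j+1)!}\,\Delta_{x'}^jq(x')
\]
is harmonic, and $h=0$ and $\partial_nh=q$ on $\{x_n=0\}$.
By Theorem~\ref{thm:main}(ii), we can arrange that $\tilde f(x')=\partial_nu(x',g(x'))$ is close to $f$ in $C^2$ near $\Sigma$.
By \eqref{eq:stability}, the zero set of $\tilde f$ near $\Phi(\Sigma)$ is exactly $\Phi(\Sigma)$, and $\tilde f$ changes sign across it.
A boundary point at which $\partial_nu\ne0$ does not belong to $\overline{Z(u)}$.
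A boundary point at which $\partial_nu$ changes sign does, because $u$ takes both signs in the intersection of $\Omega$ with any ball about that point.
Hence the graph of $g$ over $\Phi(\Sigma)$ is an open and closed subset of $\overline{Z(u)}\cap\partial\Omega$.

(b) Since $M$ is two-sided, there is a smooth function $f$ near $M$ with $f=0$ and $\nabla f\ne0$ on $M$.
By \eqref{eq:stability}, after moving $M$ slightly we may assume that $f$ is a polynomial.
The Cauchy--Kovalevskaya theorem gives a harmonic function $h$ near $M$ with $h=0$ and $\nabla h=\nabla f$ on $\{f=0\}$.
As $M$ has no closed component, $H^{n-1}(M)=0$, and $\R^n\setminus M$ is connected by Alexander duality.
Walsh's theorem and Theorem~\ref{thm:main}(i) provide a second eigenfunction as close to $h$ in $C^2$ near $M$ as we wish.
Another application of \eqref{eq:stability} gives the conclusion.

(c) Let $V$ be an open collar neighborhood of $\overline Y$.
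It retracts onto $\overline Y$, and $V\setminus\overline Y$ is diffeomorphic to $\partial Y\times(0,1)$.
Let $\iota$ be an inversion of $\mathbb S^n=\R^n\cup\{\infty\}$ centered at a point of $V\setminus\overline Y$, and put
\[
E_+=\iota(\overline Y),\qquad E_-=\iota(\mathbb S^n\setminus V).
\]
These are disjoint compact subsets of $\R^n$.
The complement of their union is homeomorphic to $V\setminus\overline Y$ minus a point, so it is connected.
Walsh's theorem and Theorem~\ref{thm:main}(i) give a second eigenfunction with $\pm u>0$ on $E_\pm$.
Then $E_+\subset\{u>0\}\subset\iota(V)$, and the retraction of $\iota(V)$ onto $E_+$ restricts to the nodal domain.
\end{proof}

\end{document}
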